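\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Dil}{\operatorname{Dil}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Horofunctions and Lyapunov exponents of automorphisms]{Horofunctions and a multiplicative ergodic theorem for automorphisms of hyperbolic groups}
\author{Claude}
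\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an Oseledets theorem for automorphisms of an arbitrary Gromov hyperbolic group. Along almost every orbit of an integrable ergodic cocycle of outer automorphisms, every conjugacy class has an exponential growth rate. The rates are determined by a random filtration by quasiconvex subgroups, and their number is bounded in terms of the first $L^2$-Betti number. For free groups and surface groups such a filtration was known for independent increments, while for general ergodic cocycles only the top rate was understood. The proof treats boundary points of the extended Thurston metric as length functions, and decomposes the group relative to the elements that they must annihilate.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a non-elementary Gromov hyperbolic group with a fixed word metric $|\cdot|$, and let $\ell(g)=\lim_n |g^n|/n$ be the stable length. Up to a bounded error, $\ell(g)$ is the length of the shortest conjugate of $g$. The \emph{dilation} of $\Phi\in\Out(\Gamma)$ is
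\[
\Dil(\Phi)=\sup_g\frac{\ell(\Phi g)}{\ell(g)},
\]
where $g$ ranges over the elements of infinite order.

Let $\theta$ be an ergodic measure preserving transformation, not necessarily invertible, of a standard probability space $(\Omega,\PP)$. A measurable map $\phi\colon\Omega\to\Out(\Gamma)$ generates the cocycle
\[
Z_n(\omega)=\phi(\theta^{n-1}\omega)\cdots\phi(\theta\omega)\,\phi(\omega).
\]
We call $\phi$ \emph{integrable} if $\int\log^+\Dil(\phi(\omega))\,d\PP<\infty$.

For cocycles of matrices, the theorem of Oseledets \cite{Ose68} gives every vector a growth rate and sorts the vectors into a finite random flag. For a single mapping class of a surface, Thurston \cite{Thu88} proved that every curve has a growth rate and that finitely many rates occur. The problem we solve is to find the common extension of these two statements: does $\ell(Z_n(\omega)g)^{1/n}$ converge for \emph{every} $g$, and how does the limit depend on $g$? To our knowledge this was open even for free groups and surface groups.

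\subsection{The Lyapunov filtration}
A \emph{system} $\cA$ is a finite, possibly empty, set of conjugacy classes of infinite quasiconvex subgroups of $\Gamma$. We refer to the subgroups as its \emph{members}, and we write $[\cA]$ for the set of infinite order elements that lie in a member. The system is \emph{almost malnormal} if, for representatives $K_1,\dots,K_p$ of its classes, $K_i\cap gK_jg^{-1}$ is finite unless $i=j$ and $g\in K_i$. An \emph{invariant random system} is a measurable map $\omega\mapsto\cA(\omega)$ such that $\phi(\omega)\cA(\omega)=\cA(\theta\omega)$ almost surely.

Let $b(\Gamma)$ be the first $L^2$-Betti number of $\Gamma$, and let $N$ be the least common multiple of the orders of its finite subgroups.

\begin{theorem}\label{thm:main}
Let $\phi\colon\Omega\to\Out(\Gamma)$ be integrable. There are an integer $k$ with $0\le k\le N\,b(\Gamma)$, numbers $\lambda_1>\dots>\lambda_k>\lambda_{k+1}=0$, and invariant random systems $\cA_1=\{\Gamma\},\cA_2,\dots,\cA_{k+1}$, of which only the last can be empty, such that the following hold for almost every $\omega$.
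\begin{enumerate}
\item Each $\cA_i(\omega)$ is almost malnormal, and each member of $\cA_{i+1}(\omega)$ lies in a member of $\cA_i(\omega)$.
\item If $g$ has infinite order and $i$ is the largest index with $g\in[\cA_i(\omega)]$, then
\[
\lim_{n\to\infty}\frac1n\log\ell(Z_n(\omega)g)=\lambda_i .
\]
\item The upper bound is uniform: if $\cA_i$ is not empty, then
\[
\lim_{n\to\infty}\frac1n\log\sup_{g\in[\cA_i(\omega)]}\frac{\ell(Z_n(\omega)g)}{\ell(g)}=\lambda_i .
\]
\end{enumerate}
\end{theorem}

For torsion-free groups the bound reads $k\le b(\Gamma)$, and it is attained for every integer value of $b(\Gamma)$ (Example~\ref{ex:sharp}).

The closest earlier results are due to Karlsson and to Horbez. Karlsson \cite{Kar14} considered ergodic cocycles of mapping classes. He combined the ergodic theorem of \cite{KL06} with Walsh's description of the horoboundary of the Thurston metric \cite{Wal14}, and showed that the curves crossing a certain random measured foliation grow at the top rate. Horbez \cite{Hor16} proved the analogue for free groups. For \emph{independent} increments he also described all the growth rates, in the spirit of Furstenberg and Kifer \cite{FK83}, by a deterministic filtration. For a single automorphism, growth is described by Levitt \cite{Lev09} for free groups, and by Coulon, Hilion, Horbez and Levitt \cite{CHHL} for toral relatively hyperbolic groups. Those results also determine polynomial factors, which we do not consider. Theorem~\ref{thm:main} removes the independence assumption and applies to all hyperbolic groups, with or without torsion.

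\subsection{Elements and random walks}
For cocycles of automorphisms one can follow elements rather than conjugacy classes. The filtration then becomes a flag of subgroups.

\begin{theorem}\label{thm:flag}
Let $S$ be a finite generating set of $\Gamma$, and let $\phi\colon\Omega\to\Aut(\Gamma)$ satisfy $\int\log\max_{s\in S}|\phi(\omega)s|\,d\PP<\infty$. There are numbers $\chi_1>\dots>\chi_p\ge0$ and random quasiconvex subgroups $\Gamma=\Gamma_1\supsetneq\Gamma_2(\omega)\supsetneq\dots\supsetneq\Gamma_p(\omega)$ such that, almost surely, $\phi(\omega)\Gamma_i(\omega)=\Gamma_i(\theta\omega)$ and
\[
\lim_{n\to\infty}\frac1n\log\bigl(1+|Z_n(\omega)g|\bigr)=\chi_i\quad\text{for all }g\in\Gamma_i(\omega)\setminus\Gamma_{i+1}(\omega),
\]
where $\Gamma_{p+1}=\emptyset$.
\end{theorem}

We also obtain the filtration of Horbez for random walks on $\Out(\Gamma)$, for every hyperbolic group $\Gamma$.

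\begin{corollary}\label{cor:iid}
In Theorem~\ref{thm:main}, suppose that the increments $\phi\circ\theta^n$ are independent with law $\mu$. Then the systems $\cA_i$ do not depend on $\omega$, and they are preserved by the group generated by the support of $\mu$.
\end{corollary}

\subsection{The extended Thurston metric and its boundary}
The number $\log\Dil(\Phi)$ is a distance for the asymmetric Thurston metric on the space of metric structures of $\Gamma$; see \cite{OR23,JMG26}. The entropy normalization in that metric plays no role here, since entropy is constant on an orbit of $\Out(\Gamma)$.

Our proof has parallels with the scheme that Jyothis and Mart\'inez-Granado \cite{JMG26} use to prove isometric rigidity for filling geodesic currents. They show that a horofunction is the logarithm of a dilation whose target is a degenerate length function $L$. In our normalization such a function has the form
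\begin{equation}\label{eq:horo}
\Psi_L(x)=\log\sup_g\frac{L(g)}{\ell_x(g)},
\end{equation}
where $\ell_x$ is the length function of the point $x$. They then read topological information from the curves that $L$ annihilates, using the decomposition of currents in \cite{BIPP21}.

We restrict the supremum in \eqref{eq:horo} to a random system, and the role of the decomposition of currents is played by a relative JSJ decomposition. In \cite{JMG26} a geometric estimate controls the boundary curves of the filled subsurface. Here the edge groups are controlled by Poincar\'e recurrence.

\subsection{Notational convention}
A group is \emph{two-ended} if it is infinite and virtually cyclic, and \emph{elementary} if it is finite or two-ended. We write $Z_n$ for $Z_n(\omega)$ when $\omega$ is fixed. The letter $\Lambda$ denotes simplicial trees and $Y$ denotes $\R$-trees. For a system, $b(\cA)$ is the sum of the numbers $b(K)$ over its conjugacy classes.

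\subsection{Outline of the paper and key ideas}
\begin{enumerate}
\item[\S2] We state the results that we quote from ergodic theory and from the theory of actions on trees.
\item[\S3] A random system with positive exponent determines a boundary length function. It comes from an $\R$-tree with finite arc stabilizers, and the elements that it does not annihilate grow at the full rate.
\item[\S4] To any conjugation invariant set of elements we attach canonical subgroups, its \emph{blocks}. Passing to blocks lowers the first $L^2$-Betti number by a definite amount.
\item[\S5] We form the blocks of the set of elements that fail to grow at the full rate, even along a subsequence. Being canonical, they form an invariant random system. They admit no tree as in \S3, so their exponent is smaller. Theorem~\ref{thm:main} follows by induction.
\item[\S6] We deduce Theorem~\ref{thm:flag} and Corollary~\ref{cor:iid}, and give examples.
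\item[\S7] We list some open questions.
\end{enumerate}

\section{Background}\label{sec:background}

This section has three parts, concerning subadditive cocycles, splittings, and $\R$-trees. We use standard facts on hyperbolic groups from \cite{BH99}. In particular, $\ell$ is bounded below by a positive constant on the elements of infinite order, every infinite subgroup contains such an element, and every such element lies in a unique maximal two-ended subgroup. Quasiconvex subgroups are finitely generated, so there are only countably many systems.

\subsection{Subadditive cocycles}
A sequence of measurable functions $a(n,\cdot)$ with $a(0,\cdot)=0$ is \emph{subadditive} if $a(n+m,\omega)\le a(n,\omega)+a(m,\theta^n\omega)$.

\begin{theorem}[Kingman \cite{Kin68}; Gou\"ezel--Karlsson {\cite[Theorem 1.1]{GK20}}]\label{thm:GK}
Let $a$ be subadditive, with $a(1,\cdot)^+$ integrable. Then $a(n,\omega)/n$ converges almost surely to $\lambda=\inf_n\frac1n\int a(n,\cdot)\,d\PP$. If $\lambda>-\infty$, then for almost every $\omega$ there are integers $n_i\to\infty$ and numbers $\delta_m\to0$ such that
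\[
a(n_i,\omega)-a(n_i-m,\theta^m\omega)\ge(\lambda-\delta_m)m\qquad\text{for all $i$ and all }1\le m\le n_i .
\]
\end{theorem}

\subsection{Splittings}
A \emph{splitting} of a group is a minimal action without inversions on a simplicial tree. The group \emph{splits} if the tree is not a point. A splitting is \emph{relative to} a set $\cB$ if every element of $\cB$ fixes a vertex. In a splitting of a hyperbolic group over elementary subgroups, the vertex groups are quasiconvex \cite[Proposition 1.2]{Bow98}.

Let $K$ be an infinite hyperbolic group, and let $\cB$ be a set of infinite order elements of $K$, which we may take to be invariant under conjugation. By accessibility, $K$ has a splitting over finite subgroups relative to $\cB$ in which no vertex group $H$ splits over a finite subgroup relative to $\cB\cap H$; see \cite[Sections 3 and 4]{GL17}. We call it a \emph{Stallings--Dunwoody splitting} relative to $\cB$. Its infinite vertex groups are the \emph{factors} of $(K,\cB)$. They are the maximal infinite subgroups that are elliptic in every splitting over finite subgroups relative to $\cB$, so they depend only on $(K,\cB)$. A two-ended factor contains an element of $\cB$, since otherwise it would split further.

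\begin{theorem}[Guirardel--Levitt {\cite[Section 9.3]{GL17}}]\label{thm:JSJ}
Let $H$ be a non-elementary hyperbolic group that does not split over a finite subgroup relative to $\cB$. Let $\Lambda_H$ be the tree of cylinders of the JSJ deformation space of $H$ over elementary subgroups relative to $\cB$. It is a splitting relative to $\cB$, possibly a point, and it depends only on $(H,\cB)$. Moreover:
\begin{enumerate}
\item Edge stabilizers are two-ended. Each edge joins a vertex whose stabilizer is a maximal two-ended subgroup to a vertex with non-elementary stabilizer. Two distinct edges at a vertex of the second kind have finite common stabilizer.
\item Call a non-elementary vertex \emph{rigid} if its stabilizer is elliptic in every splitting of $H$ over elementary subgroups relative to $\cB$, and \emph{flexible} otherwise. The stabilizer $Q$ of a flexible vertex is an extension of the fundamental group of a compact hyperbolic $2$-orbifold by a finite normal subgroup. Every element of $\cB\cap Q$ maps into a boundary subgroup.
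\end{enumerate}
\end{theorem}

If $R$ is the stabilizer of a rigid vertex, then $R$ does not split over an elementary subgroup relative to $\cB\cap R$ and the incident edge groups. Indeed, such a splitting could be used to refine $\Lambda_H$.

We measure splittings by $L^2$-Betti numbers; see \cite{Luc02}. The number $b(K)$ is finite and non-negative when $K$ is finitely generated, and it vanishes for elementary groups. If an infinite group $K$ is the fundamental group of a finite graph of groups with elementary edge groups, the Mayer--Vietoris sequence gives \cite{FV17}
\begin{equation}\label{eq:L2}
b(K)=\sum_v\Bigl(b(K_v)-\frac1{|K_v|}\Bigr)+\sum_e\frac1{|K_e|},
\end{equation}
where $1/\infty=0$.

\subsection{Actions on $\R$-trees}
An action on an $\R$-tree is \emph{non-trivial} if it has no global fixed point. The stabilizer of an arc always means the pointwise stabilizer of a non-degenerate arc.

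\begin{theorem}[Bestvina \cite{Bes88}, Paulin \cite{Pau91}; see also \cite{BS94}]\label{thm:BP}
Let $K$ be a group generated by a finite set $S_K$, and let $f_i\colon K\to\Gamma$ be injective homomorphisms. Suppose that
\[
D_i=\min_{x\in\Gamma}\max_{s\in S_K}|x^{-1}f_i(s)x|\longrightarrow\infty .
\]
Then, along a subsequence, $\ell(f_i(g))/D_i$ converges for every $g\in K$ to the translation length $L(g)$ of a non-trivial minimal action of $K$ on an $\R$-tree with elementary arc stabilizers.
\end{theorem}

The next statement is the case of finite arc stabilizers in \cite[Theorem 5.1]{Gui08}. The chain conditions required there hold because finite subgroups of a hyperbolic group have bounded order.

\begin{theorem}[Guirardel]\label{thm:Gui}
Let a hyperbolic group $R$ act non-trivially and minimally on an $\R$-tree $Y$ with finite arc stabilizers, and let $\cB_0$ be a finite set of elliptic elements. Then either $R$ splits over a finite subgroup relative to $\cB_0$, or $Y$ decomposes as a graph of actions in which each vertex action is of one of the following types:
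\begin{enumerate}
\item simplicial;
\item axial: the vertex tree is a line, on which the vertex group acts with dense orbits;
\item of Seifert type: modulo its kernel, the action is dual to an arational measured foliation on a compact $2$-orbifold.
\end{enumerate}
\end{theorem}

\section{Boundary length functions of a random system}\label{sec:boundary}

In this section we attach an exponent to every invariant random system. When the exponent is positive, we construct a length function $L$ such that \eqref{eq:horo} decreases at that rate along the orbit.

\subsection{The exponent of a system}
By ergodicity, an invariant random system is almost surely empty or almost surely non-empty. In the second case we put
\[
a(n,\omega)=\log\sup_{g\in[\cA(\omega)]}\frac{\ell(Z_n(\omega)g)}{\ell(g)} .
\]
Since $Z_n(\omega)[\cA(\omega)]=[\cA(\theta^n\omega)]$, this sequence is subadditive, and $a(1,\cdot)\le\log\Dil(\phi)$. By Theorem~\ref{thm:GK}, $a(n,\omega)/n$ converges almost surely to a constant $\lambda(\cA)$. The positive lower bound on $\ell$ gives $\lambda(\cA)\ge0$. We set $\lambda(\emptyset)=-\infty$.

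For $g$ of infinite order, let $\chi^-(\omega,g)$ and $\chi^+(\omega,g)$ be the lower and upper limits of $\frac1n\log\ell(Z_n(\omega)g)$. Almost surely,
\begin{equation}\label{eq:upper}
0\le\chi^-(\omega,g)\le\chi^+(\omega,g)\le\lambda(\cA)\qquad\text{for all }g\in[\cA(\omega)].
\end{equation}

Since $\cA$ takes countably many values, the Poincar\'e recurrence theorem shows that almost surely
\begin{equation}\label{eq:return}
Z_m(\omega)\cA(\omega)=\cA(\omega)\qquad\text{for infinitely many }m .
\end{equation}
We call these $m$ the \emph{return times} of $\cA$.

\begin{lemma}\label{lem:twoended}
Let $\mathcal E$ be an invariant random system whose members are two-ended. Almost surely, $\chi^-(\omega,g)=0$ for all $g\in[\mathcal E(\omega)]$.
\end{lemma}

\begin{proof}
Suppose that $\langle g\rangle$ has index $q$ in a member of $\mathcal E(\omega)$. At a return time $m$, the group $\langle Z_mg\rangle$ again has index $q$ in a member of $\mathcal E(\omega)$. A two-ended group has finitely many subgroups of index $q$, so $\ell(Z_mg)$ is bounded along the return times.
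\end{proof}

\subsection{The boundary point}
The following argument adapts those of \cite{Kar14,Hor16,GK20} to a random system.

\begin{proposition}\label{prop:boundary}
Let $\cA$ be an invariant random system with $\lambda=\lambda(\cA)>0$. For almost every $\omega$ there are a member $K$ of $\cA(\omega)$, a non-trivial minimal action of $K$ on an $\R$-tree $Y$ with elementary arc stabilizers, a constant $C$ and numbers $\delta_m\to0$, such that the translation length $L$ of $Y$ satisfies
\begin{equation}\label{eq:key}
L(g)\le C\,e^{-(\lambda-\delta_m)m}\,\ell(Z_mg)\qquad\text{for all $g\in K$ and }m\ge1 .
\end{equation}
In particular, $\chi^-(\omega,g)\ge\lambda$ for every $g\in K$ that is hyperbolic in $Y$.
\end{proposition}

\begin{proof}
Take $n_i$ and $\delta_m$ from Theorem~\ref{thm:GK}. After passing to a subsequence, there is a single member $K$ such that $e^{a(n_i,\omega)}$ is the supremum of $\ell(Z_{n_i}g)/\ell(g)$ over the infinite order elements of $K$, for all $i$.

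Fix a finite generating set $S_K$ of $K$. Let $f_i$ be the restriction to $K$ of an automorphism representing $Z_{n_i}$, and define $D_i$ as in Theorem~\ref{thm:BP}. If $\ell_K$ is the stable length for $S_K$, then $\ell(f_i(g))\le D_i\,\ell_K(g)$. Quasiconvexity gives a constant $C$ with $\ell_K\le C\ell$ on $K$. Hence
\[
e^{a(n_i,\omega)}\le CD_i .
\]
As $\lambda>0$, we have $D_i\to\infty$, and Theorem~\ref{thm:BP} provides $Y$ and $L$.

Let $g\in K$ have infinite order. Then $Z_mg\in[\cA(\theta^m\omega)]$. For $n_i\ge m$ this gives
\[
\ell(Z_{n_i}g)\le e^{a(n_i-m,\theta^m\omega)}\ell(Z_mg)\le CD_i\,e^{-(\lambda-\delta_m)m}\,\ell(Z_mg).
\]
Dividing by $D_i$ and letting $i\to\infty$ proves \eqref{eq:key}. For elements of finite order both sides vanish.
\end{proof}

In the notation of \eqref{eq:horo}, with the supremum taken over $K$, inequality \eqref{eq:key} says that $\Psi_L(x_m)\le-\lambda m+o(m)$, where $x_m$ is the point with length function $\ell\circ Z_m$.

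\subsection{Arc stabilizers are finite}
We now apply \eqref{eq:key} at return times.

\begin{lemma}\label{lem:small}
In Proposition~\ref{prop:boundary}, almost surely there is an integer $r$ with the following property. For every $\eta>0$ there are a generating set $S$ of $K$ with $|S|\le r$ and a point $o\in Y$ such that $d(o,so)\le\eta$ for all $s\in S$.
\end{lemma}

\begin{proof}
Fix representatives $K_1,\dots,K_p$ of the classes in $\cA(\omega)$, with finite generating sets $S_1,\dots,S_p$, and let $r=\max_j|S_j|$. At a return time $m$, some automorphism $f$ representing $Z_m$ maps $K$ onto some $K_j$. Put $S=f^{-1}(S_j)$. For $s,t\in S$, the numbers $\ell(Z_ms)$ and $\ell(Z_m(st))$ are bounded independently of $m$. If $m$ is large, \eqref{eq:key} gives $L(s)\le\eta$ and $L(st)\le\eta$.

Let $Y_s=\{y: d(y,sy)\le\eta\}$. This is a closed subtree containing the characteristic set of $s$, that is, its axis or its fixed set. We claim that $Y_s\cap Y_t\neq\emptyset$. This is clear if the characteristic sets of $s$ and $t$ meet. If they are at distance $\Delta>0$, then $L(st)=L(s)+L(t)+2\Delta$. The point of the characteristic set of $s$ closest to that of $t$ is moved by $t$ a distance $L(t)+2\Delta\le\eta$, which proves the claim. By Helly's theorem for trees, the subtrees $Y_s$ have a common point $o$.
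\end{proof}

For free groups, very small actions with dense orbits have trivial arc stabilizers \cite{LL03}. The next proposition is the analogue that we need.

\begin{proposition}\label{prop:finite}
In Proposition~\ref{prop:boundary}, almost surely the arc stabilizers of $Y$ are finite.
\end{proposition}

\begin{proof}
Suppose that an element $c$ of infinite order fixes an arc $I$. Choose $\eta$ with $2r\eta<|I|$, and take $S$ and $o$ from Lemma~\ref{lem:small}. The translates of the segments $[o,so]$, for $s\in S$, form an invariant subtree, so they cover $Y$. Any two of them are joined by a finite chain of translates. We can therefore cut $I$ into finitely many arcs $I_j$ with disjoint interiors, such that $h_j^{-1}I_j\subset[o,s_jo]$ for some $h_j\in K$ and $s_j\in S$.

The total length of the segments $[o,so]$ is less than $|I|/2$. Hence three of the arcs $h_j^{-1}I_j$, say those with $j=1,2,3$, contain a common arc $J$. Let $x$ be an interior point of $J$. Then $h_1x$, $h_2x$ and $h_3x$ are distinct points of $I$.

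The three elements $h_j^{-1}ch_j$ fix $J$, so they lie in a common two-ended group. It follows that $h_jh_1^{-1}$ belongs to the maximal two-ended subgroup $E$ of $K$ containing $c$. Since $\langle c\rangle$ has finite index in $E$, the group $E$ fixes a point $y\in Y$. The three points $h_jx$ lie in one $E$-orbit, so they have the same distance from $y$. But an arc in a tree contains at most two points at a given distance from $y$. This is a contradiction.
\end{proof}

\section{Decomposing a group relative to a set of elements}\label{sec:blocks}

This section is deterministic. All groups in it are infinite quasiconvex subgroups of $\Gamma$, so the orders of their finite subgroups divide $N$. The letter $\cB$ denotes a set of infinite order elements.

\subsection{Splittings over finite subgroups}

\begin{lemma}\label{lem:kappa}
Suppose that $K$ splits over finite subgroups, with tree $\Lambda$. Let $H_1,\dots,H_q$ be the infinite vertex groups of the quotient graph of groups, and let $\kappa=b(K)-\sum_j b(H_j)$. Then $\kappa\ge q/(2N)$. If $K$ is non-elementary, then also $\kappa\ge1/N$.
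\end{lemma}

\begin{proof}
By \eqref{eq:L2}, $\kappa=\sum_e1/|K_e|-\sum_v1/|K_v|$, so $N\kappa$ is an integer. Share the term of each edge equally between its two ends. A vertex with infinite stabilizer then contributes at least $1/(2N)$. A vertex with finite stabilizer contributes $(\deg v-2)/(2|K_v|)$, where $\deg v$ is its valence in $\Lambda$. This is non-negative by minimality, which proves the first claim. If $\kappa=0$, then $\Lambda$ is a line with finite stabilizers, and $K$ is two-ended.
\end{proof}

The set of slowly growing elements will be infinite, while Theorem~\ref{thm:Gui} concerns finite sets. The next lemma bridges the gap.

\begin{lemma}\label{lem:finitesubset}
If $R$ does not split over a finite subgroup relative to $\cB$, then the same is true for some finite subset of $\cB$.
\end{lemma}

\begin{proof}
Exhaust $\cB$ by an increasing sequence of finite sets $\cB_j$. Let $\Lambda_j$ be a Stallings--Dunwoody splitting relative to $\cB_j$, and let $\mathcal F_j$ be the set of $R$-conjugacy classes of its factors. Suppose that no $\Lambda_j$ is a point. By Lemma~\ref{lem:kappa}, $b(\mathcal F_j)\le b(R)$ and $|\mathcal F_j|\le2Nb(R)$.

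Every factor of $\Lambda_j$ is elliptic in $\Lambda_{j+1}$, so it lies in a unique factor of $\Lambda_{j+1}$. Let $H$ be a factor of $\Lambda_{j+1}$. If $H$ is elliptic in $\Lambda_j$, then it is a factor of $\Lambda_j$. Otherwise its minimal subtree in $\Lambda_j$ is a splitting of $H$ over finite subgroups, whose infinite vertex groups are the factors of $\Lambda_j$ contained in $H$. If $H$ is two-ended, there are no such factors. If $H$ is non-elementary, Lemma~\ref{lem:kappa} shows that $b(H)$ exceeds the sum of their Betti numbers by at least $1/N$.

Thus $b(\mathcal F_j)$ is non-decreasing, and for each $j$ either $\mathcal F_j\subset\mathcal F_{j+1}$ or $b(\mathcal F_{j+1})\ge b(\mathcal F_j)+1/N$. The two bounds above force $\mathcal F_j$ to be eventually constant. For large $j$, all of $\cB$ is then elliptic in $\Lambda_j$, contrary to the hypothesis.
\end{proof}

\begin{proposition}\label{prop:rips}
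Let $R$ act non-trivially on an $\R$-tree $Y$ with finite arc stabilizers, and let $\cB$ consist of elliptic elements. Then $R$ splits over an elementary subgroup relative to $\cB$.
\end{proposition}

\begin{proof}
We may assume that $Y$ is minimal and that $R$ does not split over a finite subgroup relative to $\cB$. By Lemma~\ref{lem:finitesubset} and Theorem~\ref{thm:Gui}, $Y$ decomposes as a graph of actions. Consider a vertex action whose tree is not a point.

If it is simplicial, the orbit of one of its edges gives a splitting of $R$ over a finite subgroup in which all point stabilizers of $Y$ are elliptic. This has been excluded. If it is axial, its kernel is finite, so the vertex group is virtually abelian of rank at least two. This is impossible in a hyperbolic group.

So it is of Seifert type, with finite kernel. By arationality, the point stabilizers of the vertex action have image in the orbifold group that is finite or contained in a boundary subgroup. An essential simple closed geodesic of the orbifold therefore splits the vertex group over a two-ended subgroup, relative to all these point stabilizers. Use this splitting to refine the skeleton of the graph of actions, and collapse the old edges. The result is a splitting of $R$ over a two-ended subgroup in which every point stabilizer of $Y$ is elliptic.
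\end{proof}

\subsection{Blocks}
From now on $\cB\subset K$ is invariant under conjugation. For a non-elementary factor $H$ of $(K,\cB)$, let $\Lambda_H$ be the tree of Theorem~\ref{thm:JSJ} for $(H,\cB\cap H)$.

\begin{definition}\label{def:blocks}
The \emph{blocks} of $(K,\cB)$ are the following subgroups.
\begin{enumerate}
\item[(a)] The two-ended factors.
\item[(b)] For each non-elementary factor $H$, the stabilizers in $H$ of the components of the subforest of $\Lambda_H$ spanned by the vertices that are not flexible.
\item[(c)] For each non-elementary factor $H$, and each $g\in\cB\cap H$ that fixes only flexible vertices of $\Lambda_H$, the maximal two-ended subgroup of $H$ containing $g$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:blocks}
\leavevmode
\begin{enumerate}
\item The blocks form an almost malnormal system $\cA(K,\cB)$ in $K$, and every element of $\cB$ lies in a block.
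\item An isomorphism $(K,\cB)\to(K',\cB')$ takes blocks to blocks, and edge groups of the trees $\Lambda_H$ to edge groups. The conjugacy classes of the blocks and of the edge groups are Borel functions of $\cB\in\{0,1\}^K$.
\item We have $b(\cA(K,\cB))\le b(K)$. If $K$ is non-elementary and is not a block, then $b(\cA(K,\cB))\le b(K)-1/N$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Collapse the edges of $\Lambda_H$ that have no flexible endpoint, and call the result $\Lambda'_H$. Its vertex groups are the flexible vertex groups and the blocks of type (b). So these blocks are infinite and quasiconvex, and they form finitely many conjugacy classes. The blocks of type (c) form finitely many classes by Theorem~\ref{thm:JSJ}(2). An element of $\cB$ lies in a factor $H$. If $H$ is non-elementary, the element fixes a vertex of $\Lambda_H$. In all cases it lies in a block.

The factors are almost malnormal, because they are vertex groups of a splitting over finite subgroups. So it suffices to check almost malnormality inside a non-elementary factor $H$. An element preserving two distinct components of the subforest fixes the path between them. This path contains two edges at a flexible vertex, so the element has finite order by Theorem~\ref{thm:JSJ}(1). Maximal two-ended subgroups are almost malnormal.

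It remains to compare types (b) and (c). Let $g$ be as in (c), and suppose that a non-trivial power of $g$ preserves a component of the subforest. This power fixes a vertex of the component and also a flexible vertex, hence it fixes an edge. One endpoint of this edge is stabilized by the maximal two-ended subgroup containing $g$. That endpoint is not flexible, which contradicts the choice of $g$.

(2) The factors, the trees $\Lambda_H$ and their flexible vertices depend only on $(K,\cB)$, which gives the first claim. For the second, note that $K$ and its quasiconvex subgroups have countably many splittings over elementary subgroups, up to equivariant isomorphism. For each of them, being relative to $\cB$ is a closed condition on $\cB$. The factors, the JSJ deformation spaces, the flexible vertices and the subgroups in (c) are defined from these conditions by quantifying over countable sets.

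(3) By \eqref{eq:L2} applied to $\Lambda'_H$, the number $b(H)$ is the sum of the Betti numbers of the blocks of type (b) and of the flexible vertex groups, taken up to conjugacy. Blocks of types (a) and (c) contribute zero.

A flexible vertex group $Q$ acts properly and cocompactly on a convex subset of the hyperbolic plane. Its Euler characteristic $\chi(Q)$ is negative. It is an alternating sum of the reciprocals of the orders of cell stabilizers, so $N\chi(Q)\in\Z$. The $L^2$-Euler--Poincar\'e formula gives $b(Q)\ge-\chi(Q)\ge1/N$.

Together with Lemma~\ref{lem:kappa}, this proves the first inequality. If $K$ is non-elementary and is not a block, then either $K$ splits over a finite subgroup relative to $\cB$, or $K$ is a factor and $\Lambda_K$ has a flexible vertex. In both cases at least $1/N$ is lost.
\end{proof}

\section{The Lyapunov filtration}\label{sec:filtration}

We now combine the two previous sections. The following proposition is the inductive step.

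\begin{proposition}\label{prop:step}
Let $\cA$ be an almost malnormal invariant random system with $\lambda=\lambda(\cA)>0$. There is an almost malnormal invariant random system $\cA'$ with $\lambda(\cA')<\lambda$ such that, almost surely:
\begin{enumerate}
\item every member of $\cA'(\omega)$ lies in a member of $\cA(\omega)$;
\item $\chi^-(\omega,g)=\chi^+(\omega,g)=\lambda$ for all $g\in[\cA(\omega)]\setminus[\cA'(\omega)]$;
\item $b(\cA'(\omega))\le b(\cA(\omega))-1/N$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: Construction of $\cA'$.} Put
\[
\cB(\omega)=\{g\in[\cA(\omega)]:\ \chi^-(\omega,g)<\lambda\}.
\]
This set is invariant under conjugation and depends measurably on $\omega$. Since $\chi^-(\theta\omega,\phi(\omega)g)=\chi^-(\omega,g)$, we have $\phi(\omega)\cB(\omega)=\cB(\theta\omega)$.

Let $\cA'(\omega)$ consist of the $\Gamma$-conjugacy classes of the blocks of $(K,\cB(\omega)\cap K)$, where $K$ runs over the members of $\cA(\omega)$. By Proposition~\ref{prop:blocks}, $\cA'$ is an invariant random system satisfying (1), and $\cB(\omega)\subset[\cA'(\omega)]$. It is almost malnormal in $\Gamma$, because $\cA(\omega)$ is almost malnormal in $\Gamma$ and the blocks are almost malnormal in each $K$. If $g\in[\cA(\omega)]\setminus[\cA'(\omega)]$, then $g\notin\cB(\omega)$, and (2) follows from \eqref{eq:upper}.

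\smallskip
\textbf{Step 2: Edge groups grow slowly.} Let $\mathcal E(\omega)$ consist of the two-ended members of $\cA(\omega)$ and of the edge groups of all the trees $\Lambda_H$ used in Step 1. By Proposition~\ref{prop:blocks}(2), this is an invariant random system. As $\lambda>0$, Lemma~\ref{lem:twoended} gives
\begin{equation}\label{eq:edges}
[\mathcal E(\omega)]\subset\cB(\omega)\qquad\text{almost surely.}
\end{equation}

\smallskip
\textbf{Step 3: The exponent drops.} By (1) we have $\lambda(\cA')\le\lambda$. Suppose that equality holds. Apply Propositions~\ref{prop:boundary} and~\ref{prop:finite} to $\cA'$. For almost every $\omega$ we obtain a block $B$ and a non-trivial action of $B$ on an $\R$-tree $Y$ with finite arc stabilizers, whose hyperbolic elements satisfy $\chi^-\ge\lambda$. Thus every element of $\cB(\omega)\cap B$ is elliptic in $Y$. Consequently, every two-ended subgroup of $B$ that meets $\cB(\omega)$ fixes a point of $Y$.

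Blocks of types (a) and (c) are two-ended and meet $\cB(\omega)$. So $B$ is of type (b): it is the stabilizer of a subtree $\Lambda\subset\Lambda_H$ without flexible vertices. We claim that the stabilizer $H_v$ of each vertex $v$ of $\Lambda$ fixes a point of $Y$.

If $H_v$ is two-ended, it contains an edge group, and the claim follows from \eqref{eq:edges}. Suppose that $v$ is rigid and that $H_v$ has no fixed point. By Proposition~\ref{prop:rips}, $H_v$ splits over an elementary subgroup relative to $\cB(\omega)\cap H_v$. By \eqref{eq:edges}, the incident edge groups are elliptic in this splitting. This contradicts the rigidity of $v$, and the claim follows.

Arc stabilizers of $Y$ are finite, so an infinite subgroup of $B$ fixes at most one point. Let $y_v$ be the point fixed by $H_v$. If $v$ and $w$ are adjacent, then $H_v\cap H_w$ is infinite, so $y_v=y_w$. Since $\Lambda$ is connected, all the $y_v$ are equal to one point $y$. For $h\in B$ we have $hy_v=y_{hv}$, so $B$ fixes $y$. This is a contradiction, and therefore $\lambda(\cA')<\lambda$.

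\smallskip
\textbf{Step 4: The Betti number drops.} The exponent of a system is an almost sure limit, so Step 3 shows that $\cA'(\omega)\neq\cA(\omega)$ almost surely. If a member $K$ of $\cA(\omega)$ is one of its own blocks, then by almost malnormality it is the only one. Hence some member $K$ is not a block. It is not two-ended, since by \eqref{eq:edges} a two-ended member meets $\cB(\omega)$ and is therefore its own factor. Now (3) follows from Proposition~\ref{prop:blocks}(3), summed over the classes of $\cA(\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $\cA_1=\{\Gamma\}$. As long as $\lambda(\cA_i)>0$, put $\lambda_i=\lambda(\cA_i)$ and $\cA_{i+1}=\cA_i'$. Each step lowers $b(\cA_i)$ by at least $1/N$, and $b(\cA_i)\ge0$. So the process stops after $k\le Nb(\Gamma)$ steps, at a system $\cA_{k+1}$ which is empty or has exponent $0$.

Assertion (1), and assertion (2) for $i\le k$, follow from Proposition~\ref{prop:step}. Assertion (2) for $i=k+1$ follows from \eqref{eq:upper}. Assertion (3) is the definition of $\lambda(\cA_i)$.
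\end{proof}

\section{Elements, random walks and examples}\label{sec:applications}

We first observe that the filtration is determined by the growth rates.

\begin{lemma}\label{lem:maximal}
In Theorem~\ref{thm:main}, almost surely the members of $\cA_i(\omega)$ are exactly the maximal infinite subgroups in which every element of infinite order satisfies $\chi^+(\omega,g)\le\lambda_i$.
\end{lemma}

\begin{proof}
This is clear for $i=1$. For $i>1$, the group $\Gamma$ is hyperbolic relative to the almost malnormal quasiconvex system $\cA_i(\omega)$ \cite[Theorem 7.11]{Bow12}. By Theorem~\ref{thm:main}(2), a subgroup as in the statement contains no loxodromic element for this structure. An infinite subgroup without loxodromic elements is parabolic \cite{Tuk94,Bow12}, so it lies in a member. Conversely, the members have the stated property by \eqref{eq:upper}, and none of them properly contains another.
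\end{proof}

To pass from conjugacy classes to elements we use the standard device of adding a free generator.

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
Let $\widehat\Gamma=\Gamma*\langle t\rangle$, with the generator $t$ added to the generating set. Extend each $\phi(\omega)$ by fixing $t$. The resulting cocycle in $\Out(\widehat\Gamma)$ is integrable. Let $\lambda_i$ and $\cA_i$ be given by Theorem~\ref{thm:main}. For $g\in\Gamma$ we have $\ell(gt)=|g|+1$. Hence, almost surely,
\[
\chi(\omega,g)=\lim_{n\to\infty}\frac1n\log\bigl(1+|Z_ng|\bigr)
\]
exists for all $g\in\Gamma$ and is one of the $\lambda_i$. By the triangle inequality, $\Gamma_i(\omega)=\{g\in\Gamma:\chi(\omega,g)\le\lambda_i\}$ is a subgroup, and clearly $\phi(\omega)\Gamma_i(\omega)=\Gamma_i(\theta\omega)$.

Every element of infinite order in $\langle\Gamma_i(\omega),t\rangle$ satisfies $\chi^+\le\lambda_i$. By Lemma~\ref{lem:maximal}, this subgroup lies in a member $K$ of $\cA_i(\omega)$. Conversely, if $g\in K\cap\Gamma$, then $gt\in K$, so $g\in\Gamma_i(\omega)$. Thus $\Gamma_i(\omega)=K\cap\Gamma$ is an intersection of two quasiconvex subgroups, and so it is quasiconvex.

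By ergodicity, the set of values taken by $\chi(\omega,\cdot)$ is almost surely constant. Discarding the indices $i$ for which $\lambda_i$ is not one of these values gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iid}]
By Lemma~\ref{lem:maximal}, $\cA_i(\omega)$ is a function of the increments $\phi_n=\phi(\theta^n\omega)$, $n\ge0$. Let $\nu$ be its law, a probability measure on a countable set. The system $\cA_i(\theta^n\omega)=Z_n\cA_i(\omega)$ has law $\nu$ and is independent of $\phi_0,\dots,\phi_{n-1}$. So for every system $\cA$,
\[
\PP(\cA_i=\cA\mid\phi_0,\dots,\phi_{n-1})=\nu(Z_n\cA).
\]
Let $\cA$ be an atom of $\nu$ of maximal mass. The right side is at most $\nu(\cA)$ and has mean $\nu(\cA)$, so it equals $\nu(\cA)$ almost surely. By martingale convergence, the left side tends to the indicator of the event $\{\cA_i=\cA\}$. Hence $\nu(\cA)=1$. Taking $n=1$ shows that $\Phi\cA=\cA$ for all $\Phi$ in the support of $\mu$.
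\end{proof}

\begin{example}\label{ex:sharp}
The bound $k\le b(\Gamma)$ for torsion-free groups is sharp. Let $R$ be the fundamental group of a closed hyperbolic $3$-manifold, so that $b(R)=0$. Choose pairwise non-conjugate maximal cyclic subgroups $\langle c_1\rangle,\dots,\langle c_k\rangle$ of $R$. For each $j$, amalgamate $R$ with a free group $\langle x_j,y_j\rangle$ along $c_j=[x_j,y_j]$. The resulting group $\Gamma$ is torsion-free, it is hyperbolic by \cite{BF92}, and $b(\Gamma)=k$ by \eqref{eq:L2}.

Let $\Phi$ be the identity on $R$. On $\langle x_j,y_j\rangle$, let it be induced by a pseudo-Anosov map of the one-holed torus that fixes $[x_j,y_j]$ and has stretch factor $\sigma_j$, where the $\sigma_j$ are distinct. Since $\langle x_j,y_j\rangle$ is quasiconvex, $x_j$ has exponent $\log\sigma_j$. So the constant cocycle $\Phi$ has $k$ positive exponents.
\end{example}

\begin{example}
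Without independence the filtration is in general random. Let $\Phi$ be as in Example~\ref{ex:sharp}, with filtration $(\cA_i)$, and let $\psi\colon\Omega\to\Out(\Gamma)$ take finitely many values. The cocycle generated by $\phi(\omega)=\psi(\theta\omega)\,\Phi\,\psi(\omega)^{-1}$ has the same exponents as $\Phi$, and its filtration is $(\psi(\omega)\cA_i)$.
\end{example}

\section{Further questions}\label{sec:questions}

The group $\Out(\Gamma)$ acts linearly on the cone of geodesic currents of $\Gamma$, and Theorem~\ref{thm:main} concerns the currents given by conjugacy classes. General currents can be contracted, so negative exponents must appear for them.

\begin{question}
For an ergodic cocycle such that $\phi$ and $\phi^{-1}$ are integrable, does almost surely every non-zero geodesic current on $\Gamma$ have an exponent? Do only finitely many exponents occur?
\end{question}

For the free group of rank $r$, Theorem~\ref{thm:main} gives $k\le r-1$. The better bound $(3r-2)/4$ is known for a single automorphism \cite{Lev09} and for independent increments \cite{Hor16}.

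\begin{question}
Does the bound $(3r-2)/4$ hold for all integrable ergodic cocycles?
\end{question}

Our proof uses that the increments are automorphisms, in order to carry blocks to blocks.

\begin{question}
Does every conjugacy class have an exponent for integrable ergodic cocycles of injective endomorphisms of $\Gamma$?
\end{question}

\begin{thebibliography}{BIPP21}

\bibitem[Bes88]{Bes88} M.~Bestvina. Degenerations of the hyperbolic space. \emph{Duke Math. J.} 56 (1988), 143--161.

\bibitem[BF92]{BF92} M.~Bestvina and M.~Feighn. A combination theorem for negatively curved groups. \emph{J. Differential Geom.} 35 (1992), 85--101.

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[BIPP21]{BIPP21} M.~Burger, A.~Iozzi, A.~Parreau and M.~B. Pozzetti. Currents, systoles, and compactifications of character varieties. \emph{Proc. Lond. Math. Soc.} 123 (2021), 565--596.

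\bibitem[Bow98]{Bow98} B.~Bowditch. Cut points and canonical splittings of hyperbolic groups. \emph{Acta Math.} 180 (1998), 145--186.

\bibitem[Bow12]{Bow12} B.~Bowditch. Relatively hyperbolic groups. \emph{Internat. J. Algebra Comput.} 22 (2012), 1250016.

\bibitem[BS94]{BS94} M.~Bridson and G.~A. Swarup. On Hausdorff--Gromov convergence and a theorem of Paulin. \emph{Enseign. Math.} 40 (1994), 267--289.

\bibitem[CHHL]{CHHL} R.~Coulon, A.~Hilion, C.~Horbez and G.~Levitt. PolExp growth for automorphisms of toral relatively hyperbolic groups. Preprint.

\bibitem[FK83]{FK83} H.~Furstenberg and Y.~Kifer. Random matrix products and measures on projective spaces. \emph{Israel J. Math.} 46 (1983), 12--32.

\bibitem[FV17]{FV17} T.~Fern\'os and A.~Valette. The Mayer--Vietoris sequence for graphs of groups, property (T), and the first $\ell^2$-Betti number. \emph{Homology Homotopy Appl.} 19 (2017), 251--274.

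\bibitem[GK20]{GK20} S.~Gou\"ezel and A.~Karlsson. Subadditive and multiplicative ergodic theorems. \emph{J. Eur. Math. Soc.} 22 (2020), 1893--1915.

\bibitem[GL17]{GL17} V.~Guirardel and G.~Levitt. JSJ decompositions of groups. \emph{Ast\'erisque} 395 (2017).

\bibitem[Gui08]{Gui08} V.~Guirardel. Actions of finitely generated groups on $\R$-trees. \emph{Ann. Inst. Fourier} 58 (2008), 159--211.

\bibitem[Hor16]{Hor16} C.~Horbez. The horoboundary of outer space, and growth under random automorphisms. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016), 1075--1123.

\bibitem[JMG26]{JMG26} M.~Jyothis and D.~Mart\'inez-Granado. Horoboundary and rigidity of filling geodesic currents. arXiv:2601.02059, 2026.

\bibitem[Kar14]{Kar14} A.~Karlsson. Two extensions of Thurston's spectral theorem for surface diffeomorphisms. \emph{Bull. Lond. Math. Soc.} 46 (2014), 217--226.

\bibitem[Kin68]{Kin68} J.~F.~C. Kingman. The ergodic theory of subadditive stochastic processes. \emph{J. Roy. Statist. Soc. Ser. B} 30 (1968), 499--510.

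\bibitem[KL06]{KL06} A.~Karlsson and F.~Ledrappier. On laws of large numbers for random walks. \emph{Ann. Probab.} 34 (2006), 1693--1706.

\bibitem[Lev09]{Lev09} G.~Levitt. Counting growth types of automorphisms of free groups. \emph{Geom. Funct. Anal.} 19 (2009), 1119--1146.

\bibitem[LL03]{LL03} G.~Levitt and M.~Lustig. Irreducible automorphisms of $F_n$ have north-south dynamics on compactified outer space. \emph{J. Inst. Math. Jussieu} 2 (2003), 59--72.

\bibitem[L\"uc02]{Luc02} W.~L\"uck. \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}. Springer, 2002.

\bibitem[OR23]{OR23} E.~Oreg\'on-Reyes. The space of metric structures on hyperbolic groups. \emph{J. Lond. Math. Soc.} 107 (2023), 914--942.

\bibitem[Ose68]{Ose68} V.~I. Oseledets. A multiplicative ergodic theorem. Characteristic Lyapunov exponents of dynamical systems. \emph{Trudy Moskov. Mat. Obshch.} 19 (1968), 179--210.

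\bibitem[Pau91]{Pau91} F.~Paulin. Outer automorphisms of hyperbolic groups and small actions on $\R$-trees. In \emph{Arboreal group theory}, MSRI Publ. 19, Springer, 1991, 331--343.

\bibitem[Thu88]{Thu88} W.~P. Thurston. On the geometry and dynamics of diffeomorphisms of surfaces. \emph{Bull. Amer. Math. Soc.} 19 (1988), 417--431.

\bibitem[Tuk94]{Tuk94} P.~Tukia. Convergence groups and Gromov's metric hyperbolic spaces. \emph{New Zealand J. Math.} 23 (1994), 157--187.

\bibitem[Wal14]{Wal14} C.~Walsh. The horoboundary and isometry group of Thurston's Lipschitz metric. In \emph{Handbook of Teichm\"uller theory, Vol. IV}, Eur. Math. Soc., 2014, 327--353.

\end{thebibliography}

\end{document}
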